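\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\codim}{codim}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
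\newtheorem{remark}[theorem]{Remark}
\newtheorem{para}[theorem]{}
\title{On Ng\^o's support theorem with torsion and integral coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove Ng\^o's support inequality for sheaves with coefficients in $\F_\ell$, $\Z/\ell^r$ or $\Z_\ell$, in any characteristic and for every invertible prime $\ell$. His description of the case of equality extends away from an explicit finite set of primes, and can fail at those primes. As an application, away from the same primes, the integral direct image of a $\delta$-regular fibration with integral fibers depends only on the prime-to-$\ell$ isogeny class of its generic fiber.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{} Let $f:X\to S$ be a projective morphism with $X$ smooth. By the decomposition theorem \cite{BBD}, $Rf_*\Q_\ell$ is a sum of shifted intersection complexes, and one wants to know their supports. Ng\^o's support theorem \cite[\S 7.2]{Ngo}, on which his proof of the fundamental lemma rests, treats \emph{weak abelian fibrations}. Here the fibers of $f$ have dimension $d$, and a smooth commutative group scheme $P\to S$ of relative dimension $d$ acts on $X$ with affine stabilizers. The theorem says that every support $Z$ satisfies
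\[
	\codim Z\le \delta(Z),
\]
where $\delta(Z)$ is the dimension of the affine part of $P$ over the generic point of $Z$. It also says that in the case of equality $Z$ can be seen in the top direct image $R^{2d}f_*\Q_\ell$.

The theorem has been extended to singular total spaces by Maulik--Shen \cite{MaS} and to meromorphic group actions by de Cataldo--Kim--Schnell \cite{dCKS}. Ancona--Fr\u{a}\c{t}il\u{a} \cite{AnF} showed that its polarizability hypothesis is automatic when $P$ is quasi-projective. All of this concerns coefficients in a field of characteristic zero.

The complexes $Rf_*\F_\ell$ and $Rf_*\Z_\ell$ also break into indecomposable summands. Such summands are the subject of the theories of parity sheaves \cite{JMW} and of geometric extensions \cite{HW}. Ng\^o's argument does not apply to them. They need not be shifts of perverse sheaves, and weights no longer split extensions. The freeness of the cohomology of a fiber over the homology of an abelian variety acting on it is false modulo $\ell$. Moreover, torsion classes do create supports which are invisible rationally (see \ref{ex:bielliptic}). To our knowledge it was not known whether the support theorem holds with these coefficients. This article answers that question.

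\subsection{}\label{intro:setting} Let $k$ be an algebraically closed field and $\ell$ a prime invertible in $k$. Let $E/\Q_\ell$ be a finite extension with ring of integers $\mathcal O$. The coefficient ring $\Lambda$ will be $E$, $\mathcal O$, or a non-zero quotient of $\mathcal O$. By a \emph{$\Lambda$-support} of $f$ we mean an irreducible component of the support of a direct summand of $Rf_*\Lambda$.

Throughout, we are given:
\begin{itemize}
	\item a variety $S$, a smooth variety $X$ of pure dimension $n$, and a morphism $f:X\to S$ which is projective locally on $S$;
	\item a smooth commutative group scheme $P\to S$ with connected fibers, quasi-projective locally on $S$, which acts on $X$ over $S$ with affine stabilizers.
\end{itemize}
We do not require $S$ to be smooth or $f$ to be flat, and $P$ may have any relative dimension. For $s\in S$, let $A_{\bar s}$ be the maximal abelian variety quotient of the geometric fiber $P_{\bar s}$, and put $g(s)=\dim A_{\bar s}$. The stabilizer of a point of $X_{\bar s}$ has finite image in $A_{\bar s}$. We write $N(s)$ for the least common exponent of these images. Thus $N(s)=1$ if the stabilizers are connected.

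\begin{theorem*}[See \ref{thm:support}]
	Let $Z$ be a $\Lambda$-support of $f$ with generic point $\eta$, and put $d=\dim X_\eta$.
	\begin{enumerate}
		\item We have $2d+\dim Z-\dim X\ge g(\eta)$.
		\item If equality holds and $\ell\nmid N(\eta)$, then $Z$ is a $\Q_\ell$-support. Moreover, near $\eta$ the sheaf $R^{2d}f_*\Q_\ell$ has a direct summand with support $Z$.
	\end{enumerate}
\end{theorem*}

For a weak abelian fibration, (1) reads $\codim Z\le\delta(Z)$. No prime is excluded in (1), not even those dividing the orders of finite stabilizers. In (2) the condition on $\ell$ cannot be dropped, by \ref{ex:bielliptic}.

\subsection{} A weak abelian fibration is \emph{$\delta$-regular} if $\codim Z\ge\delta(Z)$ for all $Z$. In that case equality is forced, and we obtain:

\begin{theorem*}[See \ref{cor:regular}, \ref{cor:isogeny}]
	Let $f$ be a $\delta$-regular weak abelian fibration over an irreducible base, and assume that $\ell$ divides no $N(s)$.
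	\begin{itemize}
		\item Every $\Lambda$-support of $f$ is a $\Q_\ell$-support.
		\item If $f$ is flat with geometrically integral fibers, then every non-zero direct summand of $Rf_*\Lambda$ has support $S$.
		\item Let $f$ and $f'$ be two such flat fibrations with geometrically integral fibers. If there is a finite morphism of degree prime to $\ell$ between their generic fibers, then $Rf_*\Z_\ell\cong Rf'_*\Z_\ell$.
	\end{itemize}
\end{theorem*}

Only finitely many primes are excluded, and none in the case of compactified Jacobians. Example \ref{ex:bielliptic} is not a $\delta$-regular weak abelian fibration, and we do not know whether the restriction on $\ell$ is needed in this second theorem.

\subsection{} Two earlier arguments are insensitive to the coefficients. When $g(\eta)=0$, statement (1) is the inequality of Goresky--MacPherson \cite[\S 7.3]{Ngo}, which is a count of degrees. In characteristic zero, the microlocal method of Migliorini--Shende \cite{MiS} confines the supports to components of higher discriminants. This gives (1) when the higher discriminants are known to be governed by $\delta$, as they are for integrable systems. That is not always so: the first discriminant of an elliptic surface sees a multiple fiber with smooth reduction, although $\delta=0$ there. The method also does not decide which components actually occur, which is the content of (2).

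\subsection{} We describe the proof when $Z$ is a closed point, with fiber $F$. Following de Cataldo--Migliorini \cite{dCM} and \cite{JMW}, summands supported on $Z$ are detected by an intersection form. This form is a single cohomology class on $F\times F$, namely the restriction of the diagonal of $X$. We show that this class vanishes, using that it is both algebraic and invariant.

After specializing to $\overline\F_p$, the group action has a slice $F_0\subset F$ of codimension $g$, which is stable under a finite $\ell$-group $\Gamma$. Local sections of $P$ preserve the diagonal, so the class is determined by a $\Gamma$-equivariant class on $F_0\times F$. If (1) fails, its degree exceeds $2\dim(F_0\times F)$. That would finish the proof if $\Gamma$ acted freely. In general it does not, and equivariant cohomology is non-zero in arbitrarily high degree.

We therefore embed $\Gamma$ in a torus $T$ and twist by $T\to T/\Gamma$. Over the generic point of $T/\Gamma$ the class dies because it is algebraic, by Bloch--Ogus theory. Nothing is lost on the way, for two reasons. The cohomology of a torus injects into that of its function field, and torsion line bundles on an abelian variety have no Chern class. The proof of (1) uses neither weights nor the decomposition theorem.

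\subsection{Outline} Section \ref{sec:prelim} collects preliminaries on intersection forms (\ref{sec:forms}), cycle classes (\ref{sec:diagonal}), injectivity of pullbacks (\ref{sec:inj}) and slices for group actions (\ref{sec:groups}).

In section \ref{sec:vanishing} we prove that the intersection form vanishes. We reduce to $\overline\F_p$ in \ref{sec:reduction}, pass to the twisted class in \ref{sec:twist}, and show that the twisted class is zero in \ref{sec:kill}.

Section \ref{sec:applications} deduces the support theorem (\ref{sec:support}) and its consequences for $\delta$-regular fibrations (\ref{sec:regular}).

\subsection*{Notation} A variety is a separated scheme of finite type over $k$. Cohomology is \'etale. We fix an isomorphism $\Z_\ell(1)\cong\Z_\ell$ and omit Tate twists. When no coefficients are shown they are $\Z/\ell^r$, with $r$ arbitrary; $\ell$-adic groups are obtained by passing to the limit. Commutative groups are written additively. A subgroup $\Gamma$ of such a group acts on it by $x\mapsto x-\gamma$, and actions on products are diagonal.

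\section{Preliminaries}\label{sec:prelim}

\subsection{Supports and intersection forms}\label{sec:forms}
Let $i:Z\hookrightarrow S$ be an irreducible closed subvariety with generic point $\eta$. The \emph{intersection form} of $f$ along $Z$ is the collection of natural maps
\[
	\theta^j_\Lambda:\cH^j(i^!Rf_*\Lambda)_{\bar\eta}\longrightarrow \cH^j(i^*Rf_*\Lambda)_{\bar\eta}=H^j(X_{\bar\eta},\Lambda).
\]
Its relation to direct summands is well known (compare \cite{dCM} and \cite[\S 3]{JMW}). We need the following form of it.

\begin{lemma}\label{lem:forms}\
	\begin{enumerate}[(i)]
		\item If $Z$ is an $E$-support, then $\theta_{\Q_\ell}\ne0$. If $Z$ is a $\Lambda$-support with $\Lambda\ne E$, then $\theta_{\F_\ell}\ne0$.
		\item If $\theta^j_{\Q_\ell}\neq 0$, then $Z$ is a $\Q_\ell$-support, and near $\eta$ the sheaf $R^jf_*\Q_\ell$ has a direct summand with support $Z$.
		\item If $Z$ is a closed point and $\theta_{\F_\ell}\ne0$, then $Z$ is an $\F_\ell$-support.
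	\end{enumerate}
\end{lemma}
\begin{proof}
	(i) Let $\mathcal F$ be a summand whose support has $Z$ as a component. Its stalks are perfect complexes, so derived reduction to the residue field of $\Lambda$ does not change its support. We may therefore assume that $\Lambda$ is a field. Near $\eta$ the map $i^!\mathcal F\to i^*\mathcal F$ is an isomorphism between complexes with non-zero generic stalk. Hence $\theta_\Lambda\ne0$. Finally, $\theta_\Lambda$ comes from $\theta_{\Q_\ell}$ or $\theta_{\F_\ell}$ by extension of scalars.

	(ii) Write $Rf_*\Q_\ell$ as a sum of shifted simple perverse sheaves \cite{BBD}. Let $\mathcal I$ be one of these sheaves, with support strictly containing $Z$. At $\eta$, the complex $i^*\mathcal I$ lies in degrees $<-\dim Z$ and $i^!\mathcal I$ lies in degrees $>-\dim Z$. So only the summands with support equal to $Z$ contribute to $\theta^j_{\Q_\ell}$.

	(iii) Since $\F_\ell$ is a field, for some $j$ the identity of $\F_\ell[-j]$ factors through $i^!Rf_*\F_\ell\to i^*Rf_*\F_\ell$. By adjunction, $i_*\F_\ell[-j]$ is a retract of $Rf_*\F_\ell$.
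\end{proof}

\subsection{Cycle classes}\label{sec:diagonal}

\begin{para}\label{para:c}
	Let $F\subset W\subset X$ be closed subvarieties with $F$ proper. The diagonal $\Delta\subset X\times X$ meets $F\times W$ inside $F\times F$. Its cycle class $[\Delta]\in H^{2n}_\Delta(X\times X)$ therefore restricts to a class
	\[
		c\in H^{2n}_{F\times F}(F\times W)=H^{2n}\big(\RG(F)\otimes^{L}\RG_F(W)\big).
	\]
	Let $\rho^j:H^j_F(X)\to H^j_F(W)$ be the restriction map.
\end{para}

\begin{lemma}\label{lem:kernel}
	If $c=0$, then $\rho^j=0$ for all $j$. With coefficients in $\Q_\ell$, the map $\rho^j$ vanishes if and only if the K\"unneth component of $c$ in $H^{2n-j}(F)\otimes H^j_F(W)$ vanishes.
\end{lemma}
\begin{proof}
	Poincar\'e duality identifies $\RG_F(X)$ with the shifted dual $\RG(F)^\vee[-2n]$ of the perfect complex $\RG(F)$. Contraction with $c$ is thus a morphism $\RG_F(X)\to\RG_F(W)$. For $W=X$ it sends a class $u$, up to sign, to $\mathrm{pr}_{2*}(\mathrm{pr}_1^*u\cup[\Delta])=u$. Restricting the second factor to $W$ shows that in general it induces $\pm\rho^j$.
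\end{proof}

The next lemma is the only place where we use that the diagonal is an algebraic cycle. It will be applied over a field which is not algebraically closed, where it does not follow from \'etale cohomological dimension.

\begin{lemma}\label{lem:BO}
	Let $D$ be a smooth closed subvariety of pure codimension $n$ in a smooth variety $M$. Let $h:Y\to M$ be any morphism from a Noetherian scheme of Krull dimension $<n$. Then $h^*[D]=0$ in $H^{2n}_{h^{-1}D}(Y)$.
\end{lemma}
\begin{proof}
	Let $\epsilon$ be the map from the \'etale site to the Zariski site. Put $\mathcal R_M=R\epsilon_*\Z/\ell^r$, with cohomology sheaves $\cH^q$, and define $\mathcal R_Y$ in the same way. By Bloch--Ogus \cite{BO}, each $\cH^q$ has a flasque resolution whose $p$-th term is a sum of direct images from points of codimension $p$. Hence $H^p_D(M_{Zar},\cH^q)=0$ for $p<n$, and so
	\[
		H^{2n}_D(M_{Zar},\tau_{>n}\mathcal R_M)=0 .
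	\]
	Thus $[D]$ lifts to $H^{2n}_D(M_{Zar},\tau_{\le n}\mathcal R_M)$. Using the natural map $h^{-1}\tau_{\le n}\mathcal R_M\to\tau_{\le n}\mathcal R_Y$, we see that $h^*[D]$ lifts to $H^{2n}_{h^{-1}D}(Y_{Zar},\tau_{\le n}\mathcal R_Y)$. This group is zero, because Zariski cohomology with supports vanishes in degrees $>\dim Y$ \cite[\S 1]{Har}.
\end{proof}

\subsection{Injectivity of pullbacks}\label{sec:inj}

\begin{definition}
	A morphism of varieties is \emph{faithful} if, for each base change $q:Y'\to Y$ of it and each closed $C\subset Y$, the map $q^*:H^*_C(Y)\to H^*_{q^{-1}C}(Y')$ is injective. Faithful morphisms are stable under composition and base change.
\end{definition}

\begin{lemma}\label{lem:faithful}
	The following morphisms are faithful: a torsor under a vector bundle; a finite locally free morphism of degree prime to $\ell$; a $\Gm$-torsor over an abelian variety $A$ whose class lies in $\Pic^0(A)$.
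\end{lemma}
\begin{proof}
	The first case follows from homotopy invariance and the second from the trace map. In the third, $\Pic^0(A)$ is divisible, so the Chern class of the torsor vanishes modulo $\ell^r$. Now use the Gysin sequence with supports.
\end{proof}

The use of iterated Laurent series below is familiar from the theory of cohomological invariants \cite{GMS}.

\begin{lemma}\label{lem:torus}
	Let $T$ be a torus, $\Gamma\subset T(k)$ a finite $\ell$-group, and $\xi$ the generic point of $T/\Gamma$. Let $\mathcal M\in D^b_c(T/\Gamma,\Z/\ell^r)$ have cohomology sheaves which become constant on $T$. Then $H^*(T/\Gamma,\mathcal M)\to H^*(\xi,\mathcal M)$ is injective.
\end{lemma}
\begin{proof}
	Choose coordinates $t_1,\dots,t_a$ on the torus $T/\Gamma$, and put $\Omega=k(\!(t_1)\!)\cdots(\!(t_a)\!)$. The map $\Spec\Omega\to T/\Gamma$ factors through $\xi$. So it is enough to show that $H^*(T/\Gamma,\mathcal M)\to H^*(\Omega,\mathcal M)$ is bijective.

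	As $\Gamma$ is an $\ell$-group, the cohomology sheaves of $\mathcal M$ are successive extensions of the constant sheaf $\F_\ell$. By the five lemma we may take $\mathcal M=\F_\ell$. Then the products of distinct Kummer classes $(t_i)$ form a basis of both sides. For the torus this is the K\"unneth formula, and for $\Omega$ it follows from the residue sequences.
\end{proof}

\subsection{Group actions}\label{sec:groups}

\begin{para}\label{para:invariants}
	By Chevalley's theorem, $P_{\bar s}$ is an extension of $A_{\bar s}$ by a smooth connected affine group $L_{\bar s}$. The reduced identity component of an affine stabilizer lies in $L_{\bar s}$. The stabilizers are the fibers of a group scheme of finite type over $X$, so they have boundedly many components. Hence the integers $N(s)$ exist and are bounded.

	Let $Z\subset S$ be irreducible with generic point $\eta$. The Chevalley decomposition of $P_{\bar\eta}$ spreads out over a finite cover of a dense open subset of $Z$. There the condition ``$\gamma x=x$ implies $N(\eta)\gamma\in L_{\bar s}$'' is constructible in $s$. Consequently $g(s)=g(\eta)$ and $N(s)\mid N(\eta)$ on a dense open subset of $Z$.
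\end{para}

The next lemma is a variant of the Nishi--Matsumura theorem \cite{Mat}. Our fibers are usually not normal, and for this reason we work over $\overline\F_p$, where Chevalley's extension splits up to isogeny \cite{Ari}.

\begin{lemma}\label{lem:slice}
	Let $k=\overline\F_p$. Let $G$ be a smooth connected commutative group, with Chevalley decomposition $0\to L\to G\xrightarrow{\pi}A\to0$. Let $G$ act on a non-empty reduced projective variety $F$. Suppose that $N>0$ kills $\pi(\gamma)$ whenever $\gamma\in G(k)$ has a fixed point.

	Then there are a finite $\ell$-group $\Gamma\subset G(k)$ and a $\Gamma$-stable closed subscheme $F_0\subset F$, of dimension $\dim F-\dim A$, such that:
	\begin{enumerate}[(i)]
		\item the action map $(G\times F_0)/\Gamma\to F$ is faithful;
		\item for any embedding of $\Gamma$ in a torus $T$, the projection $(G\times T)/\Gamma\to G/\Gamma$ is faithful;
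		\item if $\ell\nmid N$, then $\Gamma$ acts freely on $F_0$.
	\end{enumerate}
\end{lemma}
\begin{proof}
	We first construct an integer $m>0$ and a morphism $\varphi:F\to A$ such that
	\[
		\varphi(\gamma x)=\varphi(x)+m\,\pi(\gamma)\qquad\text{for all }\gamma\in G,\ x\in F. \tag{$*$}
	\]
	The groups $\Ext^1(A,\Gm)=A^\vee(k)$ and $\Ext^1(A,\Ga)$ are torsion, hence so is $\Ext^1(A,L)$. So there is a homomorphism $h:A\to G$ such that $\pi h$ is multiplication by some $a>0$. Through $h$, the abelian variety $A$ acts on $F$ with finite orbit maps $o_x:A\to F$. Fix an ample line bundle $\mathcal L$ on $F$. Its pullback under the action $A\times F\to F$ defines a morphism $\psi:F\to\Pic(A)$, with $\psi(x)=o_x^*\mathcal L$.

	Consider a connected component of $F$ with a base point $x_1$. The bundle $\psi(x_1)$ is ample; let $\lambda:A\to A^\vee$ be its polarization. On this component $\psi-\psi(x_1)$ takes values in $A^\vee$, and $\psi(h(y)x)=\psi(x)+\lambda(y)$. Choose an isogeny $\lambda'$ with $\lambda'\lambda=am$, using the same $m$ for all components, and put $\varphi=\lambda'\circ(\psi-\psi(x_1))$. Then $(*)$ holds for $\gamma\in h(A)$. It holds for $\gamma\in L$ because every morphism $L\to A$ is constant. Since $G=h(A)+L$ and $G\times F$ is reduced, $(*)$ holds as an identity of morphisms.

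	Put $F_0=\varphi^{-1}(0)$. By $(*)$, all closed fibers of $\varphi$ are isomorphic to $F_0$, which gives its dimension. The group $L(k)$ is $\ell$-divisible, so the $\ell$-primary part of $A[m](k)$ lifts to a subgroup $\Gamma\subset G(k)$ with $\Gamma\cap L=0$. This subgroup preserves $F_0$. An element of $\Gamma$ with a fixed point is killed by $N$, which proves (iii).

	Put $A_1=A/\pi(\Gamma)$. By $(*)$, the map in (i) is the base change along $\varphi$ of
	\[
		m\pi:\ G/\Gamma\longrightarrow A_1\longrightarrow A .
	\]
	The second arrow is an isogeny of degree prime to $\ell$. The first makes $G/\Gamma$ a commutative extension of $A_1$ by $L$. As $L$ is the product of a torus and a unipotent group, this arrow is a composite of $\Ga$-torsors and of $\Gm$-torsors pulled back from $\Ext^1(A_1,\Gm)=\Pic^0(A_1)$. So (i) follows from \ref{lem:faithful}.

	Finally, the $\Gamma$-torsor $G\to G/\Gamma$ is the pullback of $A\to A_1$. The $T$-torsor in (ii) therefore comes from torsion line bundles on $A_1$. These lie in $\Pic^0(A_1)$, and \ref{lem:faithful} applies again.
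\end{proof}

\section{Vanishing of the intersection form}\label{sec:vanishing}

\subsection{Reduction to a closed point over $\overline\F_p$}\label{sec:reduction}
We are in the situation of \ref{intro:setting}. Fix an irreducible closed subvariety $i:Z\hookrightarrow S$ contained in $f(X)$, with generic point $\eta$. Put
\[
	b=\dim Z,\qquad d=\dim X_\eta,\qquad g=g(\eta),\qquad N=N(\eta).
\]
This section is devoted to the proof of the following statement.

\begin{theorem}\label{thm:vanishing}
	Assume one of the following conditions:
	\begin{enumerate}[(A)]
		\item $2d+b-g<n$;
		\item $2d+b-g=n$, the prime $\ell$ does not divide $N$, and $\theta^{2d}_{\Q_\ell}=0$.
	\end{enumerate}
	Then $\theta_{\Z/\ell^r}=0$ for all $r$.
\end{theorem}

\begin{para}\label{para:shrink}
	We may shrink $S$ around $\eta$. Using \ref{para:invariants}, we arrange that $S$ is affine, $f$ is projective, $P$ is quasi-projective, $Z$ is smooth, and:
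	\begin{enumerate}[(a)]
		\item $\dim X_s=d$, $g(s)=g$ and $N(s)\mid N$ for all $s\in Z$;
		\item $i^*Rf_*\F_\ell$ and $i^!Rf_*\F_\ell$ have locally constant cohomology sheaves.
	\end{enumerate}
	By d\'evissage, (b) then holds for all $\Z/\ell^r$. From here on, the stabilizers enter only through (a).

	All the data descend to a finitely generated $\Z[1/\ell]$-algebra $R\subset k$, with the same properties of smoothness, projectivity and connectedness. We may assume that $Z_R$ is smooth over $R$ with geometrically irreducible fibers. After inverting an element of $R$, the complex $i^!Rf_*\F_\ell$ is constructible and its formation commutes with any base change on $R$ \cite[Th.~finitude, 1.9]{SGA}. By d\'evissage the same holds for all $\Z/\ell^r$. After shrinking $S_R$ around the generic point of $Z_R$, conditions (a) and (b) hold on all of $Z_R$.

	The maps $\theta^j_{\Z/\ell^r}$ are now the stalks of an inverse system of morphisms between locally constant sheaves on the connected scheme $Z_R$. Their vanishing, and that of $\theta^j_{\Q_\ell}$, can be tested at any one geometric point. Passing to a non-empty geometric fiber over a closed point of $\Spec R$, we may thus assume that $k=\overline\F_p$.
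\end{para}

\begin{para}\label{para:local}
	Fix a closed point $z\in Z$, and put
	\[
		F=(X_z)_{red},\qquad W=f^{-1}(Z),\qquad G=P_z .
	\]
	By (a), $\dim F=d$ and $\dim W=d+b$. On the smooth variety $Z$, the costalk at $z$ of a complex with locally constant cohomology is its stalk shifted by $[-2b]$. By proper base change, the costalk of $i^!Rf_*\Z/\ell^r\to i^*Rf_*\Z/\ell^r$ is the restriction $\RG_F(X)\to\RG_F(W)$. We obtain identifications
	\[
		H^{j+2b}_F(W)=H^j(F),\qquad \rho^{j+2b}=\theta^j .
	\]
	By \ref{lem:kernel}, it is enough to prove that the class $c\in H^{2n}_{F\times F}(F\times W)$ vanishes.

	Choose $\Gamma\subset G(k)$ and $F_0\subset F$ as in \ref{lem:slice}. Then
	\[
		\dim(F_0\times W)=2d+b-g .
	\]
	The kernels of multiplication by powers of $\ell$ on $P$ are \'etale and separated over $S$. Replace $S$ by a connected affine \'etale neighborhood of $z$ which has only one point over $z$, and replace $Z$ by its preimage. By excision this does not affect $c$. For a suitable neighborhood, $\Gamma$ extends to a group of pairwise disjoint sections of $P$. It then acts on $X$ over $S$, preserving $W$, $F$ and $F_0$.
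\end{para}

\subsection{Twisting the diagonal}\label{sec:twist}

\begin{definition}
	Let $Q$ be a smooth quasi-projective variety with a free action of $\Gamma$. Then $(Q\times\Delta)/\Gamma$ is a smooth subvariety of codimension $n$ in the smooth variety $(Q\times X\times X)/\Gamma$. We denote the restriction of its cycle class by
	\[
		c_Q\in H^{2n}_{(Q\times F_0\times F)/\Gamma}\big((Q\times F_0\times W)/\Gamma\big).
	\]
	If $Q'\to Q$ is smooth and equivariant, then $c_{Q'}$ is the pullback of $c_Q$.
\end{definition}

The group $G$ acts only on the fiber over $z$, whereas $c$ depends on a neighborhood of that fiber. To use invariance, we must extend a sufficiently large family of elements of $G$ to local sections of $P$.

\begin{lemma}\label{lem:sections}
	There is a torsor $\bar Q\to G/\Gamma$ under a vector bundle with the following property. Put $Q=\bar Q\times_{G/\Gamma}G$. Then there exist
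	\begin{itemize}
		\item a $\Gamma$-equivariant quasi-affine \'etale morphism $V\to Q\times S$ which is an isomorphism over $Q\times\{z\}$;
		\item a $\Gamma$-equivariant $S$-morphism $\sigma:V\to P$ whose fiber over $z$ is the projection $Q\to G$.
	\end{itemize}
\end{lemma}
\begin{proof}
	The variety $P/\Gamma$ is quasi-projective and smooth over $S$. By Jouanolou's device \cite[Lemme 1.5]{Jou}, there is a torsor $\tilde P\to P/\Gamma$ under a vector bundle with $\tilde P$ affine. Put $\bar Q=\tilde P_z$.

	The smooth morphism of affine schemes $\bar Q\times\tilde P\to\bar Q\times S$ has the diagonal section over $\bar Q\times\{z\}$. By \cite[Tag 07M7]{Stacks}, this section extends over an affine \'etale scheme $\bar V\to\bar Q\times S$ which is an isomorphism over $\bar Q\times\{z\}$. We obtain an $S$-morphism $\bar V\to\tilde P\to P/\Gamma$.

	Now $\bar V$ carries two $\Gamma$-torsors, the pullbacks of $P\to P/\Gamma$ and of $Q\to\bar Q$. They are identified over $\bar Q\times\{z\}$. So their scheme of isomorphisms is finite \'etale over $\bar V$, with a given section over $\bar Q\times\{z\}$. Replace $\bar V$ by this scheme, with the rest of its fiber over $z$ removed. The two torsors are then isomorphic, and we let $V$ be their common total space.
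\end{proof}

\begin{proposition}\label{prop:twist}
	Let $Q$ be as in \ref{lem:sections}. If $c_Q=0$, then $c=0$.
\end{proposition}
\begin{proof}
	Put $\mathcal X=V\times_SX$; it is \'etale over $Q\times X$. Write points of $\mathcal X\times_Q\mathcal X$ as $(v_1,x_1,v_2,x_2)$, and let $q\in Q$ be the common image of $v_1$ and $v_2$. Remove the closed subset where $v_1$ and $v_2$ are distinct but have the same image in $Q\times S$. Let $M$ be the quotient by $\Gamma$ of what remains. Consider the maps
	\begin{align*}
		\alpha&:M\to(Q\times X\times X)/\Gamma, & (v_1,x_1,v_2,x_2)&\mapsto(q,x_1,x_2),\\
		\beta&:M\to X\times X, & (v_1,x_1,v_2,x_2)&\mapsto(\sigma(v_1)x_1,\sigma(v_2)x_2).
	\end{align*}
	The map $\beta$ is well defined because $\sigma$ is equivariant. The map $\alpha$ is \'etale. The map $\beta$ is smooth, since $(v,x)\mapsto(v,\sigma(v)x)$ is an automorphism of $\mathcal X$.

	Each of the conditions $x_1=x_2$ and $\sigma(v_1)x_1=\sigma(v_2)x_2$ forces $v_1$ and $v_2$ to have the same image in $S$, hence to be equal. So the two conditions define the same smooth subvariety of $M$, and
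	\[
		\alpha^*[(Q\times\Delta)/\Gamma]=\beta^*[\Delta]
	\]
	in cohomology with supports on that subvariety.

	Let $M'\subset M$ be defined by $x_1\in F_0$ and $x_2\in W$, and let $C\subset M'$ be the locus where $x_2\in F$. On $M'$ the point $v_1$ lies over $z$, so it is determined by $q$. Thus
	\[
		M'=\big(F_0\times(V\times_SW)\big)/\Gamma .
	\]
	Restricting the equality above gives $\alpha^*c_Q=\beta^*c$ in $H^{2n}_C(M')$.

	It remains to show that $\beta^*:H^{2n}_{F\times F}(F\times W)\to H^{2n}_C(M')$ is injective. Put $F'=(Q\times F_0)/\Gamma$. Then $\beta|_{M'}$ factors as
	\[
		M'\longrightarrow F'\times W\longrightarrow F\times W,
	\]
	where the first map sends $(x_1,v_2,x_2)$ to $([q,x_1],\sigma(v_2)x_2)$. The first map is \'etale and is an isomorphism over $F'\times F$. By excision it induces an isomorphism on cohomology with these supports. The map $F'\to F$ is the composite of a base change of $\bar Q\to G/\Gamma$ with the map in \ref{lem:slice}(i). It is therefore faithful, and the claim follows.
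\end{proof}

\subsection{Vanishing of the twisted class}\label{sec:kill}
By \ref{para:local} and \ref{prop:twist}, the next two propositions complete the proof of \ref{thm:vanishing}. In both, $Q$ is as in \ref{lem:sections}.

\begin{proposition}
	In case (A) we have $c_Q=0$.
\end{proposition}
\begin{proof}
	Embed the finite abelian $\ell$-group $\Gamma$ in a torus $T$. Both $c_Q$ and $c_T$ pull back to $c_{Q\times T}$. The morphism $(Q\times T)/\Gamma\to Q/\Gamma$ is a base change of the one in \ref{lem:slice}(ii), so it is faithful. It therefore suffices to show that $c_T=0$.

	Put $Y=(T\times F_0\times W)/\Gamma$, with closed subset $\iota:C=(T\times F_0\times F)/\Gamma\hookrightarrow Y$. Let $\mathcal M$ be the derived direct image of $\iota^!\Z/\ell^r$ under $C\to T/\Gamma$. By smooth base change, the pullback of $\mathcal M$ to $T$ is the constant complex $\RG_{F_0\times F}(F_0\times W)$. Let $\xi$ be the generic point of $T/\Gamma$. By \ref{lem:torus}, the restriction map
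	\[
		H^{2n}_C(Y)=H^{2n}(T/\Gamma,\mathcal M)\longrightarrow H^{2n}(\xi,\mathcal M)=H^{2n}_{C_\xi}(Y_\xi)
	\]
	is injective. The scheme $Y_\xi$ is a twisted form of $F_0\times W$, so it has Krull dimension $2d+b-g<n$. Applying \ref{lem:BO} to $Y_\xi\to(T\times X\times X)/\Gamma$, we find that the image of $c_T$ is zero.
\end{proof}

\begin{proposition}
	In case (B) we have $c_Q=0$.
\end{proposition}
\begin{proof}
	By \ref{lem:slice}(iii), $F_0\times W$ lies in the open subset $U\subset X\times X$ on which $\Gamma$ acts freely. Put $Y=(F_0\times W)/\Gamma$ and $C=(F_0\times F)/\Gamma$. The $\ell$-adic cycle class of $(\Delta\cap U)/\Gamma$ in the smooth variety $U/\Gamma$ restricts to a class
	\[
		\bar c\in H^{2n}_C(Y,\Z_\ell).
	\]
	The class $c_Q$ is the pullback of $\bar c$ modulo $\ell^r$. We show that $\bar c=0$.

	The group containing $\bar c$ is torsion free. Indeed, the proper map $F_0\times W\to Z$ has locally constant higher direct images, by (b). The Hochschild--Serre spectral sequence gives the same for $Y\to Z$. As in \ref{para:local}, it follows that
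	\[
		H^{2n}_C(Y,\Z_\ell)=H^{2n-2b}(C,\Z_\ell).
	\]
	Now $C$ is proper of dimension $2d-g=n-b$, so this is its top cohomology group, which is free.

	We may therefore test the vanishing of $\bar c$ with coefficients in $\Q_\ell$, and after pulling back along the finite \'etale cover $F_0\times W\to Y$. There $\bar c$ becomes the restriction of $c$. The cohomology of $F_0$ lies in degrees $\le 2d-2g$, and $H^*_F(W)$ lies in degrees $\le2d+2b$. These two bounds add up to $2n$, so
	\[
		H^{2n}_{F_0\times F}(F_0\times W,\Q_\ell)=H^{2d-2g}(F_0,\Q_\ell)\otimes H^{2d+2b}_F(W,\Q_\ell).
	\]
	Hence only the component of $c$ in $H^{2d-2g}(F,\Q_\ell)\otimes H^{2d+2b}_F(W,\Q_\ell)$ contributes. By \ref{lem:kernel} this component vanishes, because $\rho^{2d+2b}=\theta^{2d}_{\Q_\ell}=0$.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{The support theorem}\label{sec:support}

\begin{theorem}\label{thm:support}
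	In the situation of \ref{intro:setting}, let $Z$ be a $\Lambda$-support of $f$ with generic point $\eta$, and put $d=\dim X_\eta$.
	\begin{enumerate}
		\item We have $2d+\dim Z-n\ge g(\eta)$.
		\item If equality holds and $\ell\nmid N(\eta)$, then $Z$ is a $\Q_\ell$-support, and near $\eta$ the sheaf $R^{2d}f_*\Q_\ell$ has a direct summand with support $Z$.
	\end{enumerate}
\end{theorem}
\begin{proof}
	By \ref{lem:forms}(i), either $\theta_{\F_\ell}$ or $\theta_{\Q_\ell}$ is non-zero. In both cases some $\theta_{\Z/\ell^r}$ is non-zero, so neither condition of \ref{thm:vanishing} holds. The failure of (A) is statement (1). Under the hypotheses of (2), the failure of (B) means that $\theta^{2d}_{\Q_\ell}\ne0$, and we conclude by \ref{lem:forms}(ii).
\end{proof}

\begin{remark}
	Let $k=\C$. By the comparison theorem, (1) holds for sheaves in the classical topology with coefficients in any field. It also holds for summands of $Rf_*\Z$: reduce modulo a prime for which the stalk at a general point of $Z$ remains non-zero.
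\end{remark}

The following example shows that the condition $\ell\nmid N(\eta)$ is needed in (2).

\begin{example}\label{ex:bielliptic}
	Assume that $2$ is invertible in $k$. Let $A$ and $A'$ be elliptic curves, and let $\tau\in A$ have order $2$. Let $B$ be the bielliptic surface obtained by dividing $A\times A'$ by the free involution $(a,x)\mapsto(a+\tau,-x)$. The group $A$ acts on $B$, and each stabilizer is $0$ or $\langle\tau\rangle$.

	Choose distinct $2$-torsion points $x_1,x_2\in A'$, and let $D_i\subset B$ be the image of $A\times\{x_i\}$. The line bundle $\mathcal N=\mathcal O_B(D_1-D_2)$ is $A$-linearized. Since $2D_1$ and $2D_2$ are fibers of $B\to A'/\pm1=\mathbb P^1$, its square has an $A$-invariant trivialization. Let $X$ be the total space of $\mathcal N$, let $f:X\to\mathbb A^1$ be the squaring map, and let $P=A\times\mathbb A^1$. The map $X\to B\times\mathbb A^1$ is finite, so $f$ is projective. For $Z=\{0\}$ we have $n=3$, $d=2$, $g=1$ and $N=2$. Thus equality holds in (1).

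	The intersection form along $Z$ is cup product with $c_1(\mathcal N)$ on $H^*(B)$. It vanishes rationally, so $Z$ is not a $\Q_2$-support. On the other hand, $\mathcal N$ is not a square in $\Pic(B)$. Indeed, a square root would be torsion, so it would pull back to an element of $\Pic^0(A)\times\Pic^0(A')$ fixed by the involution. Its second component would then be $2$-torsion. But the square of that component is $\mathcal O(x_1-x_2)$, which is non-trivial. Hence $c_1(\mathcal N)\ne0$ modulo $2$, and $Z$ is an $\F_2$-support by \ref{lem:forms}(iii).
\end{example}

\subsection{$\delta$-regular fibrations}\label{sec:regular}

\begin{para}\label{para:regular}
	In addition to \ref{intro:setting}, assume that $S$ is irreducible, that all fibers of $f$ and of $P$ have dimension $d$, and that $n=d+\dim S$. For an irreducible closed $Z\subset S$ with generic point $\eta$, put $\delta(Z)=d-g(\eta)$. Then \ref{thm:support}(1) says that every $\Lambda$-support satisfies $\codim Z\le\delta(Z)$.

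	For the rest of this section we assume that $f$ is $\delta$-regular, that is, $\codim Z\ge\delta(Z)$ for every $Z$. We also assume that $\ell$ divides no $N(s)$.
\end{para}

\begin{corollary}\label{cor:regular}
	Every $\Lambda$-support $Z$ of $f$ is a $\Q_\ell$-support and satisfies $\codim Z=\delta(Z)$. If $f$ is flat with geometrically integral fibers, then every non-zero direct summand of $Rf_*\Lambda$ has support $S$.
\end{corollary}
\begin{proof}
	By $\delta$-regularity, equality holds in \ref{thm:support}(1), so \ref{thm:support}(2) applies. Under the further assumption, the trace map identifies $R^{2d}f_*\Q_\ell$ with the constant sheaf of rank one. On no open subset of $S$ does this shef have a non-zero summand with nowhere dense support. Hence $Z=S$.
\end{proof}

When the fibers are geometrically integral, the generic fiber of $P$ is an abelian variety acting transitively on the geometric generic fiber of $f$. The latter is therefore an abelian variety as well.

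\begin{corollary}\label{cor:isogeny}
	Let $f:X\to S$ and $f':X'\to S$ be flat with geometrically integral fibers, and let each of them satisfy \ref{para:regular} for its own group scheme.
	\begin{enumerate}
		\item An endomorphism of $Rf_*\Z_\ell$ which is invertible at the generic point of $S$ is invertible.
		\item Suppose there is a finite morphism $\phi$ of degree prime to $\ell$ from the generic fiber of $f$ to that of $f'$. Then $Rf_*\Z_\ell\cong Rf'_*\Z_\ell$. In particular, for every $s\in S$,
		\[
			H^*(X_{\bar s},\Z_\ell)\cong H^*(X'_{\bar s},\Z_\ell)\qquad\text{and}\qquad H^*(X,\Z_\ell)\cong H^*(X',\Z_\ell).
		\]
	\end{enumerate}
\end{corollary}
\begin{proof}
	(1) Let $u$ be such an endomorphism of $K=Rf_*\Z_\ell$. The ring $\End(K)$ is finite over $\Z_\ell$, so $\Z_\ell[u]$ is a product of local rings. Hence $K=K_1\oplus K_0$, where $u$ is invertible on $K_1$ and a power of $u$ is divisible by $\ell$ on $K_0$. By Nakayama's lemma the generic stalk of $K_0$ vanishes. So $K_0=0$ by \ref{cor:regular}.

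	(2) Since $X$ and $X'$ are smooth of dimension $n$, base change and duality identify the Borel--Moore homology group $H^{BM}_{2n}(X\times_SX',\Z_\ell)$ with the group of morphisms between $Rf_*\Z_\ell$ and $Rf'_*\Z_\ell$, in either direction (see \cite[\S 2]{CH}). These identifications are compatible with restriction to open subsets of $S$. The closure of the graph of $\phi$ thus defines morphisms in both directions, which are $\phi^*$ and $\phi_*$ at the generic point.

	Geometrically, $\phi$ is a translate of an isogeny of degree prime to $\ell$. So $\phi^*$ is an isomorphism on cohomology with $\Z_\ell$-coefficients. So is $\phi_*$, because $\phi_*\phi^*=\deg\phi$. By (1), both composites of the two morphisms are invertible.
\end{proof}

\begin{example}[Compactified Jacobians]
	Let $X$ be the relative compactified Jacobian of a flat projective family of geometrically integral curves with planar singularities, and let $P$ be the relative Jacobian. Then $f$ is locally projective and flat, with geometrically integral fibers \cite{AIK,AK}. Assume that $X$ is smooth and $f$ is $\delta$-regular.

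	Let $\mathcal F$ be a torsion free sheaf of rank one on one of the curves, and suppose that $\mathcal F\otimes\mathcal L\cong\mathcal F$ for a line bundle $\mathcal L$. Pulling back to the normalization and dividing by torsion shows that $\mathcal L$ becomes trivial there. So $\mathcal L$ has trivial image in $A_{\bar s}$, and $N(s)=1$ for all $s$. Thus \ref{cor:regular} and \ref{cor:isogeny} apply to every prime $\ell$ invertible in $k$.
\end{example}

\end{document}
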